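\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{terminology}[theorem]{Terminology}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}_\kappa}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{The liquid drop model in high dimension: non-existence for large volumes and radial symmetry of minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

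\begin{document}
\maketitle

\begin{abstract}
We study sets of given volume in $\R^n$ that minimize the perimeter plus the Riesz energy with kernel $|x|^{-s}$. Non-existence for large volumes was known only for $s\le2$. We prove it for $s\le c_0n$, where $c_0$ is an absolute constant. In this range we show that minimizers exist exactly up to a critical volume, and that each of them is a ball or a spherical shell.
\end{abstract}

\section{Introduction}
With a general Riesz kernel, Gamow's liquid drop model is the problem
\begin{equation}\label{eq:drop}
\inf_{E\subset\R^n,\ |E|=m}P(E)+\mathcal V_\alpha(E),
\end{equation}
where
\begin{itemize}
\item $P$ is the De Giorgi perimeter,
\item $\mathcal V_\alpha(E)=\int_{E\times E}|x-y|^{-s}\dd x\dd y$, with $s=n-\alpha$,
\item $n\ge2$, $m>0$ and $\alpha\in(0,n)$.
\end{itemize}
For small $m$ the only minimizers are balls \cite{KM,Julin,BC,FFMMM}. For large $m$ the repulsion should break any set into pieces, so that no minimizer should exist. This was proved for $s<2$ in \cite{KM} (see also \cite{LO,FKN} for $n=3$, $s=1$) and for $s=2$ in \cite{FN}. The value $2$ is a real obstacle: it is the largest exponent for which the two halves of a long filament repel each other with unbounded energy. For $s>2$ the question has remained open. We refer to \cite{MPR} for a recent account, and for an answer among unions of lattice cubes.

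All minimizers are known in only a few cases. Let $m_*$ be the mass at which a ball has the same energy as two infinitely distant balls of mass $m_*/2$. For $n=3$ and $s=1$, Chodosh and Gianocca \cite{CG} proved the conjecture of Choksi and Peletier \cite{CP}: minimizers are balls, and they exist exactly for $m\le m_*$. See \cite{GZ} for nearby exponents and \cite{planar} for the planar model. In each fixed dimension, Bonacini and Cristoferi \cite{BC} proved the same picture for $s$ small enough. Minimizers other than balls are known to exist for screened kernels \cite{BMP}.

G\'en\'erau and Oudet \cite{GO} asked whether minimizers cease to exist at large mass for every exponent, and whether a minimizer of \eqref{eq:drop} can be different from a ball. We address both questions for a range of exponents proportional to the dimension.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. If $n\ge2$ and $0<s\le c_0n$, there is a mass $m_c(n,s)\in(0,\infty)$ such that
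\begin{enumerate}
\item problem \eqref{eq:drop} has a minimizer if and only if $m\le m_c$,
\item every minimizer is a ball or a spherical shell, i.e.\ the region between two concentric spheres.
\end{enumerate}
Moreover $m_c/m_*\to1$ as $n\to\infty$ and $s/n\to0$.
\end{theorem}

Shells cannot be left out of this statement.

\begin{proposition}\label{prop:shell}
The constant $c_0$ can be chosen so that the following holds for large $n$. If $5\log n\le s\le c_0n$, then $m_c>m_*/2$, and for $m_*/2\le m\le m_c$ every minimizer is a shell with a non-empty hole.
\end{proposition}

We do not compute $c_0$, and the theorem is new only in high dimension. It says nothing about $s>c_0n$. In particular the case $n=3$, $2<s<3$ is left open.

In high dimension, moving a unit sphere by $1/n$ changes the enclosed volume by a constant factor, while the potential changes by a factor $1+O(s/n)$. The proof exploits this difference of scales, and all its constants have to be independent of $n$ and $m$.

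In section \ref{sec:first} we collect first properties of minimizers. In section \ref{sec:radial} we derive two inequalities from radial deformations. They are used in section \ref{sec:large} to show that a minimizer contains a drop of definite volume and almost nothing else, which bounds its mass. Radial symmetry is proved in section \ref{sec:sym}, and section \ref{sec:critical} identifies the set of admissible masses. Two lemmas are proved in the appendices.

\section{First properties of minimizers}\label{sec:first}
\begin{notation}
We set $\eps=s/n$. Until the end of section \ref{sec:critical}, and in the appendices, $n$ is large and $\eps$ is small. The letters $c,C$ denote positive absolute constants. We divide the Lebesgue measure and $\mathcal H^{n-1}$ by the volume of the unit ball $B$, so that $|B|=1$ and $P(B)=n$. The isoperimetric inequality then gives
\begin{equation}\label{eq:iso}
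P(F)\ge n|F|^{1-1/n}\ge|F|(n-\log|F|).
\end{equation}
We put $K(z)=k|z|^{-s}$, $v_E=K*1_E$, $\I(E,F)=\int_Fv_E$ and $V(E)=\I(E,E)$. The constant $k$ is chosen so that $V(B)=1$, hence $k\le2^s$. Finally $\E=P+\kappa V$.
\end{notation}

Problem \eqref{eq:drop} is equivalent, by a dilation, to minimizing $\E$ at volume $m$, and only the product $\kappa m^{(1+\alpha)/n}$ matters. The infimum does not change if finite families of infinitely distant sets are allowed as competitors.

\begin{terminology}
A minimizer $\Om$ of $\E$ of volume $m$ is \emph{normalized} if either $m=1$ and $\kappa\le1$, or $m\ge1$ and $\kappa=1$.
\end{terminology}

\begin{lemma}\label{lem:basic}
Let $\Om$ be a normalized minimizer.
\begin{enumerate}
\item We have $\E(\Om)\le(n+2)m$ and $\kappa V(\Om)\le Cm$.
\item If $|F|+|F'|=m-\mu$ with $0\le\mu\le m/2$, and $V(F)+V(F')\le V(\Om)$, then $\E(\Om)\le\E(F)+\E(F')+(n+C)\mu$.
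\item The support of $1_\Om$ is compact and connected, and $|\Om\cap B_1(x)|\ge8^{-n}$ at each of its points $x$.
\item For every $C^1$ vector field $X$, the first variations satisfy
\[
\delta P[X]+\kappa\,\delta V[X]=\lambda\int_\Om\dv X,\qquad
\lambda=\frac{(n-1)P(\Om)+(2n-s)\kappa V(\Om)}{nm}\le n+C.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Compare $\Om$ first with $\lfloor m\rfloor$ equal balls, and then with two copies of $2^{-1/n}\Om$. The second comparison gives
\begin{equation}\label{eq:two}
\kappa V(\Om)(1-2^{-\alpha/n})\le(2^{1/n}-1)P(\Om).
\end{equation}

(ii) Dilate $F$ and $F'$ to total volume $m$. With $\theta=m/(m-\mu)$, this gives $\theta^{-1}\E(\Om)\le P(F)+P(F')+\theta\kappa(V(F)+V(F'))$. Now use (i).

(iii) Let $\mu(t)=|\Om\cap B_t(x)|$ and suppose $\mu(1)\le8^{-n}$. For a.e.\ $t<1$, point (ii) with $F=\Om\setminus B_t(x)$ gives $n\mu^{1-1/n}\le2\mu'+2n\mu$. Thus $(\mu^{1/n})'\ge3/8$, a contradiction. Hence the support is bounded. If it were disconnected, moving its parts apart would decrease $V$.

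(iv) Follow the flow of $X$ and restore the volume by a dilation.
\end{proof}

Once an origin is chosen, we use the variables
\[
r=|x|,\qquad\omega=x/r,\qquad q=(n-1)\log r,\qquad u=e^{q/2}=r^{(n-1)/2}.
\]
Note that $(n-1)/r\ge n-1-q$. We write $E_t=E\cap\{q<t\}$, and $\nu_r=\nu\cdot\omega$, where $\nu$ is the outer normal on the reduced boundary $\partial^*E$. The next lemma is proved in appendix \ref{ap:kernel}.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item If $S$ is a bounded radial set, then $v_S$ is non-increasing in $r$ and $r^sv_S$ is non-decreasing.
\item If $t\ge0$ and $F,F'\subset\{q<t\}$, then $\I(F,F')\ge e^{-C\eps(1+t)}(|F||F'|)^{1+C\eps}$.
\end{enumerate}
\end{lemma}

\section{Radial deformations}\label{sec:radial}
For a function $g$ of $u$, set $\av g=g+ug'/2$. Then
\begin{equation}\label{eq:div}
\dv(g\omega)=(n-1)\av g/r,\qquad\dv(gx)=(n-1)\av g+g.
\end{equation}
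Given an increasing function $w(u)\geq0$, let $\Psi(x)=w^{2/(n-1)}\omega$ and $A=(w/u)^2$, so that $\av A=ww'/u$. The map $\Psi$ stretches tangential directions by $a=A^{1/(n-1)}$ and the radial direction by $auw'/w$. So its Jacobian is $a\av A$, and it multiplies the area of a surface element with normal $\nu$ by
\begin{equation}\label{eq:area}
\sqrt A\,\sqrt{A\nu_r^2+w'^2(1-\nu_r^2)}\le\tfrac12A(1+\nu_r^2)+\tfrac12w'^2(1-\nu_r^2).
\end{equation}

\subsection{Cutting along a sphere}
A plain cut creates too much perimeter for our purpose. We cut along $\{q=t\}$, with $t>0$, and close up the outer piece by pulling it to the origin. Take $w=u-e^{t/2}$ on $\{q>t\}$ and set
\[
\xi=e^{-(q-t)/2},\qquad E^t=\Psi(E\cap\{q>t\}),\qquad\rho(t)=\int_{E\cap\{q>t\}}(q+4)\,\xi\dd x.
\]
Here $A=(1-\xi)^2$, and the Jacobian is $J=(1-\xi)^{(n+1)/(n-1)}$. The volume lost is $\mu=|E|-|E_t|-|E^t|$.

\begin{lemma}\label{lem:cut}
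Let $E$ be a bounded set of finite perimeter, and assume that $\{q=t\}$ carries no perimeter. Then $0\le\mu\le\rho(t)/2$, $V(E^t)\le V(E\setminus E_t)$, and
\[
P(E)\ge P(E_t)+P(E^t)+n\mu-\rho(t)+\frac12\int_{\partial^*E\cap\{q>t\}}(1-A)(1-\nu_r)^2.
\]
\end{lemma}
\begin{proof}
The right side of \eqref{eq:area} equals $1-(1-A)\nu_r-\frac12(1-A)(1-\nu_r)^2$. Since $\av{1-A}=\xi$, the divergence theorem gives
\[
\int_{\partial^*E\cap\{q>t\}}(1-A)\nu_r=\mathcal H^{n-1}(E\cap\{q=t\})+\int_{E\setminus E_t}\frac{n-1}r\,\xi .
\]
The first term on the right is the new part of the boundary of $E_t$. As $1-J\le\frac{n+1}{n-1}\xi$, we have $\mu\le\rho(t)/2$ and $n\mu\le(n+3)\int_{E\setminus E_t}\xi$. So the last integral is at least $n\mu-\rho(t)$.

Finally, the radial stretch of $\Psi$ is at least $1$, so $|\Psi(x)-\Psi(y)|^2\ge a(x)a(y)|x-y|^2$. Since $Ja^{-s/2}=a^{(n+1-s)/2}\le1$, the Riesz energy does not increase.
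\end{proof}

\begin{lemma}\label{lem:cutmin}
Let $E=\Om$ be a normalized minimizer. For any origin and a.e.\ $t>0$,
\begin{enumerate}
\item $\kappa\,\I(\Om_t,\Om\setminus\Om_t)\le C\rho(t)$,
\item one of the sets $G=\Om_t$, $G=\Om$ satisfies $P(G)\le(n+C)|G|+C\rho(t)$ and $|G|\le2|\Om_t|+\rho(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $\mu\le m/2$, combine lemma \ref{lem:cut} with lemma \ref{lem:basic}(ii) for the pair $\Om_t,\Om^t$. Otherwise $\kappa V(\Om)\le Cm\le C\rho(t)$.

(ii) If $|\Om^t|\ge m/2$, apply lemma \ref{lem:basic}(ii) to $\Om^t$ alone, and take $G=\Om_t$. Otherwise $m\le2|\Om_t|+2\mu$, and we take $G=\Om$.
\end{proof}
Both sides of (i) are continuous in $t$, so (i) holds for all $t>0$.

\subsection{Weighted volumes of a minimizer}
Let $t_*=(n-1)\log\frac1{20\eps}$. For $0<b\le1/4$ define
\[
Y_0(b)=-\log\int_\Om e^{-bq_+},\qquad Y_t(b)=-\log\int_\Om e^{-b|q-t|}\quad(0<t\le t_*).
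\]

\begin{lemma}\label{lem:weights}
Let $\Om$ be a normalized minimizer. For any origin,
\begin{enumerate}
\item $Y_0(b)\ge-C$ if $C\eps\le b\le1/4$,
\item $Y_t(\beta)\le C+C\frac\beta b\,Y_t(b)_++C\beta bt$ if $0<\beta\le b\le1/4$ and $0\le t\le t_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step one.} We deform $\Om$ by a weight. Let $\psi(q)=\log(1+e^q)$ if $t=0$, and $\psi(q)=\sqrt{1+(q-t)^2}$ if $t>0$. Then $|\psi'|\le1$, $\psi'\ge0$ for $q\ge t$, and $q_+\le t+\psi$. Take $w=ue^{-b\psi/2}$, so that
\[
A=e^{-b\psi},\qquad w'=\sqrt A\,(1-b\psi'),\qquad\av A=A(1-b\psi').
\]
Put $M=\int_\Om\av A$ and $y(b)=-\log M$. Then $|y-Y_t|\le1$. Let $\bar\psi$ be the mean of $\psi$ for the probability measure $1_\Om\av A\dd x/M$. Differentiating $M$ in $b$ gives $|y'-\bar\psi|\le4/3$. By Jensen's inequality $|\Psi(\Om)|\ge Me^{-b\bar\psi/(n-1)}$, so \eqref{eq:iso} gives
\begin{equation}\label{eq:lower}
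P(\Psi(\Om))\ge M(n+y-b\bar\psi).
\end{equation}

\emph{Step two.} We bound the same perimeter from above, using the first variation along $X=\eta x$, where $\eta=\frac1u\int_0^uw'^2$. We have $(u(\eta-A))'=(w'-w/u)^2\le b^2A$, and $A(\tau u)\le\tau^{-2b}A(u)$ for $\tau\le1$. Therefore
\[
0\le\eta-A\le2b^2A,\qquad0\le\av{\eta-A}\le2b^2A,\qquad\av\eta=\tfrac12(\eta+w'^2).
\]
The tangential divergence of $X$ is $\frac{n-1}2\big(\eta(1+\nu_r^2)+w'^2(1-\nu_r^2)\big)$. Comparing it with \eqref{eq:area} and using $1+\nu_r^2\ge2\nu_r$, we get
\begin{equation}\label{eq:upper}
P(\Psi(\Om))\le\frac{\delta P[X]}{n-1}-\int_{\partial^*\Om}(\eta-A)\nu_r=\frac{\delta P[X]}{n-1}-\int_\Om\frac{n-1}r\av{\eta-A}.
\end{equation}
Next, differentiation of the double integral and \eqref{eq:div} give
\begin{align*}
\delta V[X]={}&\int_\Om v_\Om\big(2(n-1)\av\eta+(2-s)\eta\big)\\
&-s\iint_{x,z\in\Om,\ |x|>|z|}K(x-z)\,(\eta(x)-\eta(z))\frac{|x|^2-|z|^2}{|x-z|^2}.
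\end{align*}
On $\{q\ge t\}$ we have $w'^2\le A\le\eta$, so $\eta$ is non-increasing there. Hence only points with $|z|\le1/(20\eps)$ give a positive integrand. For these, the last fraction is at most $1+(10\eps|x-z|)^{-1}$. Also
\[
\int_{|z|<1/4}\frac{K(z)}{|z|}\dd z\le C\,2^s4^{s+1-n}.
\]
Splitting at $|x-z|=1/4$, we see that $s$ times the double integral is at most $\frac{9n}{20}\int_\Om\eta v_\Om+\int_\Om\eta$. Thus $\delta V[X]\ge\frac n2\int_\Om Av_\Om-2\int_\Om A$. We insert this and lemma \ref{lem:basic}(iv) in \eqref{eq:upper}. As $\lambda-(n-1)/r\le C+q_+$, we obtain
\[
P(\Psi(\Om))\le(n+C)M+Cb^2(t+\bar\psi)M-\frac\kappa2\int_\Om Av_\Om.
\]
With \eqref{eq:lower}, this gives an absolute constant $C_1$ such that
\begin{equation}\label{eq:ode}
y+\frac\kappa{2M}\int_\Om Av_\Om\le C_1+C_1b^2t+b(1+C_1b)\,y'.
\end{equation}

\emph{Step three.} We integrate \eqref{eq:ode}, as in Herbst's argument for logarithmic Sobolev inequalities \cite{BGL}. The derivative of $(y-C_1)(1+C_1b)/b$ is at least $-C_1t$. Integration over $[\beta,b]$ gives (ii).

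Point (i) is trivial if $m=1$, so let $\kappa=1$ and $t=0$. Lemma \ref{lem:kernel}(ii) gives $V(\Om_\tau)\ge c(e^{-C\eps\tau}|\Om_\tau|^2-1)$ for $\tau\ge0$. For $b\ge2C\eps$, the Cauchy--Schwarz inequality then yields
\[
\int_\Om Av_\Om\ge c\int_0^\infty be^{-b\tau}V(\Om_\tau)\dd\tau\ge c\Big(\int_0^\infty be^{-b\tau}|\Om_\tau|\dd\tau\Big)^2-C\ge cM^2-C.
\]
By \eqref{eq:ode}, there is an absolute $M_0$ such that $(1/M)'\ge c/b$ whenever $M\ge M_0$. If $M(b)$ exceeded both $M_0$ and $1/(c\log2)$, then $1/M$ would vanish somewhere in $[b/2,b]$. This is impossible, and (i) follows.
\end{proof}

\section{Non-existence of large volume minimizers}\label{sec:large}
\subsection{Finding one drop}
We need the following statement on almost isoperimetric sets. Its proof is postponed to appendix \ref{ap:overlap}.

\begin{lemma}\label{lem:overlap}
Let $\delta\ge1$, and let $G$ satisfy $0<|G|\le e^\delta$ and $P(G)\le(n+\delta)|G|$. Then there is a point $a$ such that $|G\cap B_{1+C\delta/n}(a)|\ge e^{-C\delta}$.
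\end{lemma}

\begin{proposition}\label{prop:drop}
For every normalized minimizer there is a choice of origin such that $|\Om_{C_2}|\ge1/C_2$, where $C_2\ge1$ is an absolute constant.
\end{proposition}
\begin{proof}
Let $\beta$ be a small absolute constant, fixed below, and assume $\eps$ small compared with $\beta$. No constant $C$ in this proof depends on $\beta$. Let $y_*$ be the infimum of $Y_0(\beta)$ over all origins, and let $\delta=1+\max(y_*,0)$. Choose an origin with $Y_0(\beta)\le\delta$.

By Jensen's inequality and lemma \ref{lem:weights}(i), the mean of $\beta q_+/2$ for the weight $1_\Om e^{-\beta q_+}$ is at most $Y_0(\beta)-Y_0(\beta/2)\le C\delta$. By Fubini's theorem,
\[
\int_0^\infty\!\beta e^{-\beta t}\big(\rho(t)+\beta t|\Om_t|\big)\dd t\le C\!\int_\Om(1+\beta q_+)e^{-\beta q_+}\le C\delta\!\int_0^\infty\!\beta e^{-\beta t}|\Om_t|\dd t.
\]
So for a set of $t$ of positive measure we have $|\Om_t|>0$, $\rho(t)\le C\delta|\Om_t|$ and $\beta t\le C\delta$. For such $t$, lemma \ref{lem:weights}(i) gives $|\Om_t|\le Ce^{\beta t}\le e^{C\delta}$.

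By lemma \ref{lem:cutmin}(ii), some subset of $\Om$ satisfies the hypotheses of lemma \ref{lem:overlap} with $C\delta$ in place of $\delta$. We obtain a new origin for which
\begin{equation}\label{eq:new}
|\Om_{C\delta}|\ge e^{-C\delta}.
\end{equation}
For this origin $Y_0(1/4)\le C\delta$, and lemma \ref{lem:weights}(ii) gives $y_*\le C+C\beta\delta$. If $\beta$ is small enough, then $\delta\le C$, and \eqref{eq:new} is the claim.
\end{proof}

\subsection{The drop repels the rest}
\begin{proposition}\label{prop:tail}
Given $\kappa_0\in(0,1]$, there are $\beta,C'>0$ such that the following holds when $n$ is large and $\eps$ is small, depending on $\kappa_0$. If $\Om$ is a normalized minimizer with $\kappa\ge\kappa_0$, and the origin is given by proposition \ref{prop:drop}, then $|\Om\setminus\Om_t|\le C'e^{-\beta t}$ for all $t\ge0$.
\end{proposition}
Taking $\kappa_0=1$ and $t=0$, we see that \emph{the volume of a normalized minimizer is bounded by an absolute constant}.

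\begin{proof}
Let $\beta$ be small, depending on $\kappa_0$, and let $\eps$ be small compared with $\beta$. Set $W(t)=\int_{\Om\setminus\Om_t}e^{-\beta q}$. By lemma \ref{lem:weights}(i), $W\le C$.

\emph{Step one.} We show that
\begin{equation}\label{eq:W}
\kappa_0W(t)^2\le C\rho(t)\qquad\text{for }t\ge C_2.
\end{equation}
Since $W(t)=\int_t^\infty\beta e^{-\beta\tau}|\Om_\tau\setminus\Om_t|\dd\tau$, there is $\tau>t$ such that $|\Om_\tau\setminus\Om_t|\ge\frac12W(t)e^{\beta\tau/2}$. By lemma \ref{lem:kernel}(ii), the interaction of this set with $\Om_{C_2}$ is at least $cW(t)^{1+C\eps}\ge cW(t)^2$. Now apply lemma \ref{lem:cutmin}(i).

\emph{Step two.} Let $L\ge4$ be an absolute constant, fixed below. We prove by induction that
\begin{equation}\label{eq:ind}
W(Q/4)\le e^{-\beta Q}\qquad\text{for }Q=2^jL/\beta,\quad j\geq 0,\quad Q/4\le t_*.
\end{equation}
Fubini's theorem gives $\int_{C_2}^{1/\beta}\rho(t)\dd t/t\le C\int_\Om e^{-\beta q_+}\le C$. With \eqref{eq:W}, this yields $\kappa_0W(1/\beta)^2\le C/\log\frac1{C_2\beta}$. So the case $j=0$ holds if $\beta$ is small enough.

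Assume \eqref{eq:ind} for $Q$, and let $t=Q/2\le t_*$. Lemma \ref{lem:weights}(i) with $b=\beta/2$ gives $|\Om_{Q/4}|\le Ce^{\beta Q/8}$. Hence
\[
\int_\Om e^{-\beta|q-t|}\le e^{-\beta Q/4}|\Om_{Q/4}|+e^{\beta t}W(Q/4)\le Ce^{-\beta Q/8}.
\]
Lemma \ref{lem:weights}(ii) now reads
\[
\beta Q/8\le C+C\tfrac\beta b\,Y_t(b)_++C\beta bQ.
\]
Fix $b$ small and $L$ large, both absolute, so that the first and last terms on the right are each at most $\beta Q/32$. Then $Y_t(b)\ge cQ$, where $c$ does not depend on $\beta$. It follows that $\rho(t)\le CQe^{-cQ}$. Since $Q\ge1/\beta$, inequality \eqref{eq:W} gives $W(Q/2)\le e^{-2\beta Q}$ if $\beta$ is small enough. This completes the induction.

\emph{Step three.} By \eqref{eq:ind}, $W(t)\le e^{-2\beta t}$ for $L/\beta\le t\le t_*$. Fix $R$ with $(R^2/(R+2))^\beta>64$, and assume $R+1\le1/(20\eps)$. If the support of $1_\Om$ met $\partial B_{R+1}$, lemma \ref{lem:basic}(iii) would give
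\[
8^{-n}(R+2)^{-\beta(n-1)}\le W((n-1)\log R)\le R^{-2\beta(n-1)},
\]
which is false. The support is connected and meets $B_R$, so $\Om\subset B_{R+1}$ and $W(t_*)=0$. Thus $W(t)\le C'e^{-2\beta t}$ for all $t\ge0$. Summing over unit intervals of $q$ proves the claim.
\end{proof}

\section{Minimizers are balls or shells}\label{sec:sym}
In this section $\Om$ runs through a sequence of minimizers with $n\to\infty$ and $\eps\to0$, and $o(1)$ refers to this sequence. By proposition \ref{prop:tail} we may rescale so that $|\Om|=1$ and $\kappa\le C$. This shifts $q$ by a bounded amount.

Let $\sigma$ be the uniform probability measure on $\partial B$, with its $L^2$ norm $\|\cdot\|$, scalar product $(\cdot,\cdot)$ and Laplacian $\Delta$. Almost every ray from the origin meets a set $E$ of finite perimeter in a locally finite union of intervals. We call their lower endpoints \emph{entries}. By slicing, for any interval $I$,
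\begin{equation}\label{eq:entries}
\int\sum_{\text{entries }u\in I}2nu^2\dd\sigma=2\int_{\partial^*E\cap\{u\in I\}}(\nu_r)_-\le\int_{\partial^*E\cap\{u\in I\}}(1-\nu_r).
\end{equation}
As we do not know that $\partial\Om$ is a graph, we use an averaged height function.

\begin{lemma}\label{lem:height}
Let $0<u_-<u_+$, $\Sigma=\partial^*E\cap\{u_-<u<u_+\}$ and $T=\int_\Sigma(1-\nu_r)$. Let $h(\omega)=u_-+\int_{u_-}^{u_+}1_E\dd u$, the integral being taken along the ray of direction $\omega$. Then for $\tau>0$,
\[
\|\nabla e^{\tau\Delta}h\|^2\le T\Big(\frac n2+\frac{u_+}{u_-\sqrt\tau}\Big),\qquad(h,h-e^{\tau\Delta}h)\le T\Big(\frac{n\tau}2+\frac{2u_+\sqrt\tau}{u_-}\Big).
\]
\end{lemma}
\begin{proof}
Let $Z=\nabla e^{\tau\Delta}h$ and $\varphi=(h,-\Delta e^{\tau\Delta}h)$. Then $\|Z\|^2\le\varphi$, and $|Z|\le u_+/\sqrt\tau$ by the gradient estimate for the heat semigroup \cite{BGL}. The divergence theorem, applied to the fields $Z(\omega)/u$ and $|Z(\omega)|^2\omega/u^2$, gives
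\[
\varphi=-\frac{n-1}{2n}\int_\Sigma\frac{Z\cdot\nu}u,\qquad\int_\Sigma\frac{|Z|^2\nu_r}{u^2}\le n\|Z\|^2.
\]
Since $|Z\cdot\nu|^2\le2|Z|^2(1-\nu_r)$, the Cauchy--Schwarz inequality yields
\[
\varphi^2\le\frac T2\int_\Sigma\frac{|Z|^2}{u^2}\le\frac T2\Big(n\varphi+\frac{Tu_+^2}{u_-^2\tau}\Big).
\]
This proves the first bound, with $\varphi$ on the left. The second follows by integrating in $\tau$.
\end{proof}

\subsection{Convergence to a ball}
We use the theorem of Dolbeault, Esteban, Figalli, Frank and Loss \cite[Corollary 1.2]{DEFFL}. For the standard Gaussian measure $\gamma$ in any dimension and $f\in H^1(\gamma)$, it states that
\begin{equation}\label{eq:deffl}
2\int|\nabla f|^2\dd\gamma-\int f^2\log\frac{f^2}{\int f^2\dd\gamma}\dd\gamma\ge c\inf_{\theta\in\R,\,a\in\R^n}\int(f-\theta e^{a\cdot x})^2\dd\gamma.
\end{equation}

\begin{proposition}\label{prop:conv}
We have $P(\Om)=n+o(1)$, $V(\Om)=1+o(1)$ and, after translations, $|\Om\triangle B|\to0$.
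\end{proposition}
\begin{proof}
It suffices to argue along a subsequence. Take the origin of proposition \ref{prop:drop}.

\emph{Step one.} We have $\int_1^\infty\rho(t)\dd t/t\le C$. So we can choose $t\to\infty$ with $t\le\log\log n$, $\eps t\to0$ and $\rho(t)\to0$, such that lemma \ref{lem:cut} applies.

We claim that $|\Om_t|\to1$. If $\kappa$ is bounded below, this is proposition \ref{prop:tail}. If $\kappa\to0$, then $P(\Om)\le n+\kappa$. Lemma \ref{lem:cut} and \eqref{eq:iso} give $|\Om_t|\log(1/|\Om_t|)\le\kappa+\rho(t)$, and the claim follows from $|\Om_t|\ge c$.

Lemma \ref{lem:kernel}(ii) now gives $V(\Om)\ge1-o(1)$, while $V(\Om)\le1$ by the Riesz rearrangement inequality. Comparison with $B$ gives $P(\Om)=n+o(1)$. By lemma \ref{lem:cut} and \eqref{eq:iso} again, $P(\Om_t)\le n|\Om_t|+o(1)$. Hence
\[
T:=\int_{\partial^*\Om_t}(1-\nu_r)=P(\Om_t)-\int_{\Om_t}\frac{n-1}r\le\int_{\Om_t}(1+q)+o(1)\le t+2.
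\]

\emph{Step two.} Let $h$ be the height function of $\Om$ with $u_\pm=e^{\pm t/2}$. By \eqref{eq:entries}, the rays with an entry in $(u_-,u_+)$ have measure at most $Te^t/n$. Every other ray meets $\Om\cap\{u_-<u<u_+\}$ in $(u_-,h)$. In this region $\mathrm dx=(1+O(t/n))\dd(u^2)\dd\sigma$, and below it $1+q<0$. Therefore
\[
\|h\|^2=1+o(1),\qquad T\le\int h^2\log h^2\dd\sigma+o(1).
\]
Let $f=e^{\tau\Delta}h$ with $\tau=n^{-3/2}$. Lemma \ref{lem:height} gives $\|f-h\|\le n^{-1/5}$ and $2\|\nabla f\|^2/(n-2)\le T+o(1)$. Extend $f$ and $h$ to $\R^n$ as functions of degree zero, so that $\int|\nabla f|^2\dd\gamma=\|\nabla f\|^2/(n-2)$. The left side of \eqref{eq:deffl} is then $o(1)$. We obtain vectors $a$ such that $h-e^{a\cdot x/2-|a|^2/4}\to0$ in $L^2(\gamma)$.

\emph{Step three.} Since $h^2\le e^t$, we have $|a|^2\le2t+C$. For $x$ of law $\mathcal N(a,\mathrm{Id})$, the difference $a\cdot x-\sqrt n\,a\cdot\omega$ tends to $0$ in probability. Hence
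\[
\log h^2-\sqrt n\,a\cdot\omega+|a|^2/2\to0\quad\text{in measure for }h^2\dd\sigma.
\]
Now let $x$ be uniform in $\Om$. Its direction has law $h^2\dd\sigma$, up to $o(1)$ in total variation. With probability $1-o(1)$ it satisfies $|q|<t$ and $q\le\log h^2$, and so
\[
\tfrac n2\big(|x-a/\sqrt n|^2-1\big)=q-\sqrt n\,a\cdot\omega+|a|^2/2+o(1)\le o(1).
\]
Thus, up to a volume $o(1)$, $\Om$ lies in a ball of radius $1+o(1/n)$.
\end{proof}

\subsection{Exact symmetry}
As in \cite{Julin}, we linearize $V$ by using that $K$ is positive definite. Here we linearize at a shell adapted to $\Om$.

\begin{proposition}\label{prop:sym}
Far enough along the sequence, $\Om$ is a ball or a spherical shell.
\end{proposition}
\begin{proof}
\emph{Step one.} We choose the origin and the shell. Pick $u_-=\frac12+o(1)$, $u_+=2+o(1)$ and $u_1$ with $1<nu_1^2<2$, such that no sphere with one of the corresponding radii carries perimeter. This excludes only countably many values.

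Let $\Theta$ be the function $1/u$ truncated to $[1/u_+,1/u_-]$, minus $1/u_+$. Choose the origin that maximizes $\int_\Om\Theta$. Then $\int_\Om\Theta\ge\int_B\Theta-o(1)$, so we still have $|\Om\triangle B|\to0$. Moreover $\int_\Om\nabla\Theta=0$, which means that the height function satisfies $\int h\,\omega\dd\sigma=0$.

Let $B'=\{u<u_1\}$, $U=\Om\cup B'$ and $H=B'\setminus\Om$. After a dilation, which multiplies $u_1$ and $u_\pm$ by $1+O(1/n)$, we may assume $|U|=1$. Let $B_0$ be the centered ball of volume $|H|$, possibly empty, and let $S=B\setminus B_0$. Then $|S|=|\Om|$, and
\[
0\ge\E(\Om)-\E(S)=D+\kappa\iint K(x-y)\,(1_\Om-1_S)(x)\,(1_\Om-1_S)(y),
\]
where $D=P(\Om)-P(S)+2\kappa\int(1_\Om-1_S)v_S$. The Riesz kernel is strictly positive definite, so it is enough to prove $D\ge0$.

\emph{Step two.} We bound $D$ from below. We have $P(\Om)=P(U)+P(H)-2a_1$, with $a_1=\mathcal H^{n-1}(\partial B'\setminus\Om)$. Also $P(H)\ge P(B_0)$. Lemma \ref{lem:kernel}(i) and $v_S(1)\le1$ give $\int_Hv_S\le\int_{B_0}v_S$ and $|v_S(r)-v_S(1)|\le|r^{-s}-1|$. Hence
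\[
D\ge P(U)-n-2a_1-2\kappa\int_{U\triangle B}|r^{-s}-1|.
\]
Apply lemma \ref{lem:cut} to $U$ with $t=2\log u_+$, and call $T_+$ its last term. Let $N=|U\setminus U_t|=o(1)$. Then $\rho(t)\le CN$, and \eqref{eq:iso} gives $P(U^t)+n\mu\ge nN+|U^t|\log(1/N)$. (The last term is read as $0$ if $N=0$.)

Let $T_-$ and $T_0$ be the integrals of $1-\nu_r$ over the parts of $\partial^*\Om$ where $u_1<u<u_-$ and $u_-<u<u_+$. Then
\[
P(U_t)\ge T_-+T_0+\int_{U_t}\frac{n-1}r=T_-+T_0+n-(n-1)N-(n-1)\int_{U_t\triangle B}|r^{-1}-1|.
\]
With $\Phi=(n-1)|r^{-1}-1|+2\kappa|r^{-s}-1|$, we arrive at
\begin{equation}\label{eq:D}
D\ge T_-+T_0+T_++|U^t|\log\frac1N-CN-2a_1-\int_{U_t\triangle B}\Phi.
\end{equation}
On $(u_1,u_+)$ we have $\Phi\le C|q|e^{|q|/4}\le n/2$, and on $(u_-,u_+)$ we have $\Phi\le(1+o(1))|q|$. On $(u_1,2u_+)$ we have $\mathrm dx=(1+o(1))\dd(u^2)\dd\sigma$.

\emph{Step three.} We estimate the negative terms ray by ray. Let $g=h-1$, and note that $\|g\|\to0$. Call a direction \emph{bad} if $|g|>1/4$ or if its ray has an entry in $(u_-,2u_+)$. Let $\mathcal B$ be the set of bad directions. They contribute at most $C\sigma(\mathcal B)$ to the last two terms of \eqref{eq:D}.

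A good ray meets $\Om\cap\{u_-<u<2u_+\}$ exactly in $(u_-,h)$. The Jacobian $J$ is at least $1/4$ for $u\ge2u_+$, so $N\le C\sigma(\mathcal B)+4|U^t|$. The part $u>u_-$ of a good ray contributes at most
\[
(1+o(1))(h^2\log h^2-h^2+1)\le\tfrac52g^2
\]
to the integral of $\Phi$.

If a good ray misses $\Om$ somewhere in $[u_1,u_-)$, let $u_e$ be its last entry there. Its share of $2a_1$, plus the integral of $\Phi+1$ over its gaps, is at most $2nu_1^2+2n(u_e^2-u_1^2)=2nu_e^2$. By \eqref{eq:entries}, $T_-$ pays for these terms. So, if $N_-$ is the total volume of the gaps of good rays,
\begin{equation}\label{eq:D2}
D\ge\Pi-\tfrac52\|g\|^2-C\sigma(\mathcal B),\qquad\Pi:=T_0+T_++N_-+|U^t|.
\end{equation}

\emph{Step four.} We estimate $\sigma(\mathcal B)$ and $\|g\|$. On $(u_+,2u_+)$, the integrand of $T_+$ is at least $(\nu_r)_-$. By \eqref{eq:entries}, the rays with an entry in $(u_-,2u_+)$ have measure at most $C\Pi/n$.

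Let $\mathcal G=\{|g|>1/4\}$, so that $\sigma(\mathcal G)\to0$. Fix $\theta>0$ and take $\tau=\theta/n$. By hypercontractivity on the sphere \cite{MW}, $\|e^{\tau\Delta}g\|_{L^p}\le\|g\|$ for $p=1+e^\theta$. With lemma \ref{lem:height} and H\"older's inequality,
\[
\tfrac1{16}\sigma(\mathcal G)\le2\|g-e^{\tau\Delta}g\|^2+2\int_{\mathcal G}(e^{\tau\Delta}g)^2\le(\theta+o(1))T_0+o(\|g\|^2).
\]
As $\theta$ is arbitrary, $\sigma(\mathcal B)=o(\Pi+\|g\|^2)$.

Let $\bar g=o(1)$ be the mean of $g$. On good rays $h^{2n/(n-1)}-1=\frac{2n}{n-1}g+O(g^2)$. So the constraint $|U|=1$ gives $|\bar g|\le C(\|g\|^2+\sigma(\mathcal B)+\Pi)$, and hence $\bar g^2=o(\Pi+\|g\|^2)$.

Finally, $g-\bar g$ contains only spherical harmonics of degree at least $2$, whose eigenvalues are at least $2n$. Lemma \ref{lem:height} with $\tau=1/(10n)$ gives
\[
(1-e^{-1/5})\|g-\bar g\|^2\le(\tfrac1{20}+o(1))T_0,\qquad\text{so that}\qquad\|g-\bar g\|^2\le T_0/3.
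\]
Thus $\|g\|^2\le(\frac13+o(1))\Pi$, and \eqref{eq:D2} gives $D\ge(\frac16-o(1))\Pi\ge0$.
\end{proof}

\section{The critical mass}\label{sec:critical}
The sequence in section \ref{sec:sym} was arbitrary. So all minimizers are balls or shells when $n$ is large and $\eps$ is small, and proposition \ref{prop:conv} holds uniformly over minimizers. We now work at volume $1$.

By Novaga and Pratelli \cite[Proposition 1.2 and Lemma 3.4]{NP}, the infimum of $\E$ equals $\sum_i\E(E_i)$ for a finite family of sets with volumes $p_i>0$ and $\sum p_i=1$. Each $E_i$ is a minimizer for its own volume.

\begin{proof}[Proof of theorem \ref{thm:main}]
\emph{Step one.} Suppose that $\kappa\le C$ and that such an optimal family has at least two sets. We show that $\max p_i\le1-c$. Dilating the sets separately shows that they share the same multiplier $\lambda$, given by the formula of lemma \ref{lem:basic}(iv). If some $p_i\ge1/2$, then $\lambda\le n+C$. By \eqref{eq:iso}, every $j$ satisfies $\lambda\ge(n-1)p_j^{-1/n}$. So $p_j\ge c$ for all $j$, and the claim follows.

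\emph{Step two.} Let $\mathcal K$ be the set of $\kappa$ for which a minimizer exists. It is non-empty by \cite{FFMMM}, and bounded by proposition \ref{prop:tail}. Let $\kappa<\kappa'$ with $\kappa'\in\mathcal K$, and let $\Om'$ minimize $\mathcal E_{\kappa'}$. Test each of the two problems with the solution of the other. This shows that an optimal family for $\kappa$ satisfies $\sum P(E_i)\le P(\Om')$. By \eqref{eq:iso} and proposition \ref{prop:conv}, $\sum p_i\log(1/p_i)=o(1)$, so $\max p_i\to1$. By step one the family is a single set, and $\kappa\in\mathcal K$.

For fixed $n$, centered balls and shells of volume $1$ and bounded perimeter form a compact family, and the infimum is continuous in $\kappa$. Therefore $\mathcal K=(0,\kappa_c]$ for some $\kappa_c\leq C$.

\emph{Step three.} By \eqref{eq:two} and proposition \ref{prop:conv}, $\kappa_c\le2\log2+o(1)$. For $\kappa=\kappa_c+1/n$, an optimal family has at least two sets, and $V(E_i)\ge(1-o(1))p_i^2$ by proposition \ref{prop:conv}. Comparison with $B$ gives
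\[
\sum p_i\log(1/p_i)\le\kappa\Big(1-\sum p_i^2\Big)+o(1).
\]
The left side is at least $2\log2\,(1-\sum p_i^2)$. Indeed, for two masses this is the classical bound of the binary entropy from below by $4\log 2\;p(1-p)$, and the general case follows by splitting off one mass at a time. Since $1-\sum p_i^2\ge c$ by step one, we get $\kappa_c\to2\log2$.

The coupling that corresponds to $m_*$ is $\kappa_*=n(2^{1/n}-1)/(1-2^{-\alpha/n})$, which also tends to $2\log2$. Hence $m_c/m_*=(\kappa_c/\kappa_*)^{n/(1+\alpha)}\to1$.

\emph{Step four.} The theorem is now proved for $n\ge n_0$ and $\eps\le\eps_0$, with absolute constants $n_0,\eps_0$. Fix $n<n_0$. By \cite[Theorems 2.11 and 2.12]{BC}, for $s$ small enough balls are the only minimizers up to a finite mass, and there is no minimizer beyond it. Decreasing $c_0$ covers these finitely many dimensions.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:shell}]
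We have just seen that $m_c>m_*/2$. The masses in question correspond to $1/2\le\kappa\le C$. Suppose that $B$ is a minimizer. Lemma \ref{lem:basic}(ii), whose proof applies for $\kappa\le C$, with $F=B\setminus B_{1/2}$ gives $\kappa\inf_{B_{1/2}}v_B\le3n+C$. By Jensen's inequality and \eqref{eq:k} below,
\[
\inf_{B_{1/2}}v_B\ge k\,(5/4)^{-s/2}\ge(8/5-o(1))^{s/2}\ge n^{1.1}.
\]
This is a contradiction for large $n$.
\end{proof}

\appendix
\section{Appendix: Proof of lemma \ref{lem:kernel}}\label{ap:kernel}
Let $0<p\le n-2$, and let $M(r,r')$ be the mean of $|x-y|^{-p}$ over $|x|=r$, $|y|=r'$. By superharmonicity, $M$ is non-increasing in each variable. Hence $r^pM(r,r')=M(1,r'/r)$ is non-decreasing in $r$. This proves (i), for the exponent $s$ and also for $s+2$.

Let $m_p=\iint_{B\times B}|x-y|^{-p}$. Since $|B\cap(B+z)|$ is proportional to $\int_{|z|/2}^1(1-\tau^2)^{(n-1)/2}\dd\tau$, the number $m_p$ is a Beta integral. Using also that $m_p$ is log-convex in $p$ with $m_0=1$, we find
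\begin{equation}\label{eq:k}
k^{-2/s}=m_s^{2/s}\le\frac{m_{s+2}}{m_s}=\frac{(n-s)(2n-s)}{4(n-s-2)(n-s-1)}=\frac12+o(1).
\end{equation}

Point (ii) is an analogue of Borell's reverse hypercontractivity \cite{Borell}. By scaling, we may assume $t=0$. Let $T$ and $T'$ be the Brenier maps from the uniform probability on $B$ to those on $F$ and $F'$ \cite{Villani}. As in Gromov's proof of the isoperimetric inequality, $\dv T\ge n|F|^{1/n}$ in the sense of distributions. So for a.e.\ $r<1$, the mean of $T\cdot x$ over $\partial B_r$ is at least $r^2|F|^{1/n}$. Since $|T|\le1$, the mean of $|T-x|^2$ over $\partial B_r$ is at most $2(1-r)+\frac2n\log\frac1{|F|}$.

Let $\Ex$ be the expectation for the probability on $B\times B$ with density proportional to $|x-y|^{-s-2}$. By (i), the law of $|x|$ has density $r^{n-s-3}$ times a non-decreasing function, so $\Ex(1-|x|)\le C/n$. Again by (i), $\Ex[x-y\mid x]$ is a non-negative multiple of $\omega$, of length at most $2$. As $(T(x)-x)\cdot\omega\le1-|x|$, we get $\Ex[(T(x)-x)\cdot(x-y)]\le C/n$. The same estimates hold for $T'$, and so
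\[
\Xi:=\Ex\big[|T(x)-T'(y)|^2-|x-y|^2\big]\le\frac Cn\Big(1+\log\frac1{|F||F'|}\Big).
\]
Finally, Jensen's inequality for the probability $K(x-y)\dd x\dd y$ on $B\times B$ gives
\[
\frac{\I(F,F')}{|F||F'|}=\iint_{B\times B}K(x-y)\Big(\frac{|T(x)-T'(y)|^2}{|x-y|^2}\Big)^{-s/2}\ge\exp\Big(-\frac s2\,\frac{m_{s+2}}{m_s}\,\Xi\Big).
\]
With \eqref{eq:k}, this proves (ii).\qed

\section{Appendix: Proof of lemma \ref{lem:overlap}}\label{ap:overlap}
We turn $G$ into an almost Gaussian random vector $Z$, and then rotate the pair formed by $Z$ and an independent Gaussian. Such rotations are a classical way to characterize Gaussian extremizers \cite{Carlen}. The conclusion is related to the stability results of \cite{ELS}, and the conditioning is in the spirit of \cite{GGMT}.

We write $\mathsf h$, $\mathsf J$ and $\mathsf I$ for entropy, Fisher information and mutual information. We use the Blachman--Stam inequality, de Bruijn's identity and the logarithmic Sobolev inequality \cite{DCT}. The last one states that, if $\Gamma$ has law $\mathcal N(0,\theta\,\mathrm{Id})$, then
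\begin{equation}\label{eq:lsi}
\mathsf h(Z)-\mathsf h(\Gamma)\ge\tfrac12(n-\theta\,\mathsf J(Z)).
\end{equation}

\emph{Step one.} We have $\int P(G\cap B_1(a))\dd a=P(G)+n|G|$ and $\int|G\cap B_1(a)|\dd a=|G|$. So \eqref{eq:iso} provides $a$ with $|G\cap B_1(a)|\ge(2+\delta/n)^{-n}\ge e^{-n-\delta}$. We may therefore assume $\delta\le cn$, with $c$ small. By approximation, after doubling $\delta$, we may also assume that $G$ is smooth and bounded.

Let $X$ be a Cheeger set of $G$, i.e.\ a subset minimizing $\Lambda=P(X)/|X|$. Then $ne^{-\delta/n}\le\Lambda\le n+\delta$. So $R=(n-1)/\Lambda$ satisfies $|\log R|\le C\delta/n$. By \cite{CCN}, $\partial X$ is a $C^{1,1}$ hypersurface outside a closed singular set contained in $G$. A point touched by an exterior ball is regular, since its tangent cones are area minimizing and lie in a half-space. Inward variations show that the sum of the principal curvatures $\kappa_i$ is at most $\Lambda$ a.e.

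Let $d(z)=R+\operatorname{dist}(z,X)$. Almost every $z\notin X$ can be written $z=x+(d-R)\nu(x)$, where $x=x(z)$ is its nearest point in $\partial X$. The Jacobian of these coordinates is $\prod(1+(d-R)\kappa_i)$. By the Heintze--Karcher comparison \cite{HK}, its quotient by $(d/R)^{n-1}$ is non-increasing in $d$ and at most $1$.

\emph{Step two.} Let $\theta=4R^2/n$, and let $\Gamma$ have law $\mathcal N(0,\theta\,\mathrm{Id})$, with density $\phi(|z|)$. Note that $\Pb(|\Gamma|<R)\le e^{-cn}$. Let $Z$ be independent of $\Gamma$, with density $\phi(d(z))/M$. By step one,
\[
M\le|X|R^{-n}\le e^{C\delta},\qquad\Ex\,d(Z)^2\le\Ex\big[|\Gamma|^2\,\big|\,|\Gamma|>R\big]\le(n+1)\theta.
\]
The score $\mathsf S$ of $Z$ equals $-d\,\nu/\theta$ outside $X$ and $0$ in $X$. Hence $\mathsf J(Z)\le(n+1)/\theta$. Moreover
\[
\mathsf h(Z)-\mathsf h(\Gamma)=\log M+\tfrac12(\Ex\,d^2/\theta-n),
\]
and this quantity is at least $-1/2$ by \eqref{eq:lsi}. We deduce that
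\begin{equation}\label{eq:Z}
M\ge e^{-1},\qquad\Ex\,d^2\ge\theta(n-C\delta),\qquad\mathsf h(Z)-\mathsf h(\Gamma)\le C\delta.
\end{equation}
Also $\Pb(Z\in X)\le e^{C\delta-cn}\le1/10$, if $\delta/n$ is small enough.

\emph{Step three.} Let $U=Z+\Gamma$ and $W=Z-\Gamma$, which have the same law. The Blachman--Stam inequality gives $\mathsf J(Z+\sqrt\tau\,\Gamma)\le(n+1)/(\theta(1+\tau))$. So $\mathsf h(U)\le\mathsf h(Z)+\frac{n+1}2\log2$ by de Bruijn's identity. Hence
\[
\mathsf I(U;W)=2\mathsf h(U)-\mathsf h(Z)-\mathsf h(\Gamma)-n\log2\le C\delta.
\]
Inequality \eqref{eq:lsi}, for $U$ and the variance $2\theta$, gives $j:=n-2\theta\,\mathsf J(U)\le C\delta$.

Set $\zeta(Z)=Z+\theta\mathsf S$, which equals $x-R\nu$ outside $X$. Set $e(U)=\Ex[W\mid U]$, so that by symmetry $e(W)=\Ex[U\mid W]$. The score of $U$ equals both $\Ex[\mathsf S\mid U]$ and $-\Ex[\Gamma\mid U]/\theta$. Therefore $e(U)=\Ex[\zeta(Z)\mid U]$ and $\Ex|e(U)-U|^2=2\theta(n-j)$. Since $\zeta(Z)-U=\theta\mathsf S-\Gamma$ and $\Ex|U-W|^2=4n\theta$, Pythagoras' theorem gives
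\begin{gather*}
\Ex|\zeta(Z)-e(U)|^2=\Ex|\zeta(Z)-e(W)|^2\le(2j+1)\theta,\\
\Ex|U-e(W)|^2=2\theta(n+j),\qquad\Ex\big|Z-\tfrac12(U+e(U))\big|^2=\tfrac12\theta(n+j).
\end{gather*}

Let $a=e(W)$. Given $(Z,\Gamma)$, draw $\tilde Z$ from the conditional law of $Z$ given $U$. Then $(\tilde Z,U)$ has the law of $(Z,U)$, and $\mathsf I(\tilde Z;a)\le\mathsf I(U;W)\le C\delta$. By the triangle inequality,
\[
\Ex|e(U)-a|^2\le4(2j+1)\theta,\qquad\Ex|\zeta(\tilde Z)-a|^2\le9(2j+1)\theta\le C\delta\theta.
\]
The conditional mean of $\tilde Z$ is $\frac12(U+e(U))$, so the parallelogram identity gives
\begin{align*}
\Ex|\tilde Z-a|^2&=\tfrac12\theta(n+j)+\tfrac12\Ex|U-a|^2+\tfrac12\Ex|e(U)-a|^2-\tfrac14\Ex|U-e(U)|^2\\
&\le\theta(n+6j+2).
\end{align*}

\emph{Step four.} Let $\Xi=(|\tilde Z-a|^2-d(\tilde Z)^2)/(2\theta)$. By \eqref{eq:Z}, $\Ex\,\Xi\le C\delta$. If $\tilde Z$ and $a$ were independent, the mean of $e^{-\Xi}$ would be $1/M\le e$. The entropy inequality thus gives $\Ex\,\Xi_-\le\mathsf I(\tilde Z;a)+\log(1+e)$, and so $\Ex\,\Xi_+\le C\delta$.

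For $\tilde Z\notin X$ we have $\tilde Z=\zeta+d\nu$ and $x=\zeta+R\nu$. Therefore
\[
|x-a|^2-R^2=\frac Rd\,2\theta\,\Xi+\Big(1-\frac Rd\Big)|\zeta-a|^2.
\]
By Markov's inequality, there is $r=1+C\delta/n$ such that the event $\{\tilde Z\notin X,\ x(\tilde Z)\in B_r(a)\}$ has probability at least $1/2$. Since $\mathsf I(\tilde Z;a)\le C\delta$, it has probability at least $e^{-C\delta}$ under the product of the two laws. So for some deterministic point $a$, step one gives
\[
e^{-C\delta}\le\Pb\big(Z\notin X,\ x(Z)\in B_r(a)\big)\le\frac{P(X;B_r(a))}{nR^{n-1}M}.
\]
Hence $P(X;B_r(a))\ge ne^{-C\delta}$. On the other hand, the minimality of $X$ gives $P(X\setminus B_\tau(a))\ge\Lambda|X\setminus B_\tau(a)|$. For a.e.\ $\tau$ this means
\[
P(X;B_\tau(a))\le\mathcal H^{n-1}(X\cap\partial B_\tau(a))+\Lambda|X\cap B_\tau(a)|.
\]
Averaging over $\tau\in(r,r+1/n)$ yields $|X\cap B_{r+1/n}(a)|\ge e^{-C\delta}$.\qed

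\end{document}
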